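\documentclass[10pt]{amsart}
\usepackage{amsmath,amssymb,mathrsfs}
\usepackage[margin=1.2in]{geometry}
\numberwithin{equation}{section}
\newtheorem{theo}[equation]{Theorem}
\newtheorem{lemm}[equation]{Lemma}
\newtheorem{coro}[equation]{Corollary}
\newtheorem{prop}[equation]{Proposition}
\theoremstyle{definition}
\newtheorem{rema}[equation]{Remark}
\newcommand{\Qp}{\mathbb{Q}_p}
\newcommand{\GL}{\mathrm{GL}}
\newcommand{\Hom}{\mathrm{Hom}}
\newcommand{\Ext}{\mathrm{Ext}}
\newcommand{\Fil}{\mathrm{Fil}}
\newcommand{\Bun}{\mathrm{Bun}}
\newcommand{\Hk}{\mathrm{Hk}}
\newcommand{\Sh}{\mathrm{Sh}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\alg}{\pi^{\mathrm{alg}}}
\newcommand{\cA}{\mathcal{A}}
\newcommand{\cD}{\mathcal{D}}
\newcommand{\cE}{\mathcal{E}}
\newcommand{\cF}{\mathcal{F}}
\newcommand{\cL}{\mathcal{L}}
\newcommand{\cM}{\mathcal{M}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cV}{\mathcal{V}}
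\newcommand{\bU}{\mathbf{U}}
\newcommand{\fm}{\mathfrak{m}_\rho}

\begin{document}

\title[Hodge parameters for supercuspidal representations]{Rapoport--Zink towers and Hodge parameters for supercuspidal representations of $\GL_n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Let $K$ be a finite extension of $\Qp$, let $n\geq3$, and let $\alg$ be an irreducible locally algebraic representation of $\GL_n(K)$ with supercuspidal smooth factor. It determines the Deligne--Fontaine module $D$ and the Hodge--Tate weights of a de Rham representation, but not its Hodge filtration. For each embedding $\tau$ of $K$ and each $1\leq j\leq n-1$, we use the Rapoport--Zink tower over the Grassmannian $\mathrm{Gr}(j,n)$ to construct a locally analytic representation $\Pi^{\tau,j}$ with $\Ext^1(\Pi^{\tau,j},\alg)\cong\wedge^jD_\tau$. Consider a Hecke eigenspace containing $\alg$ in the completed cohomology of a definite unitary group. We prove that exactly one line of extensions maps to it non-trivially on $\alg$, and that this is the Pl\"ucker line of the $j$-dimensional step of the Hodge filtration. This gives the $\Ext^1$ isomorphisms and the extension classes predicted by Breuil, for all supercuspidal representations and all simple roots; the finiteness and uniqueness assertions of his conjecture are not proved here. As a consequence, the locally analytic Hecke eigenspace determines the local Galois representation. Nothing is assumed about the residual representation or the position of the Hodge filtration. The main new ingredient is the vanishing of a cup product on an incidence variety between two towers.
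\end{abstract}

\maketitle
\setcounter{tocdepth}{2}
\tableofcontents

\section{Introduction}

Let $p$ be an odd prime and $n\geq3$. We fix a totally real field $F^+$, with $F^+\neq\mathbb{Q}$ unless $n$ is prime, and an imaginary quadratic field $F_0$ in which $p$ splits. Let $\bU$ be a unitary group over $F^+$ which is compact at infinity and isomorphic to $\GL_n$ over $F:=F^+F_0$. We choose a place $v\mid p$ of $F^+$ and a place of $F$ above it, so that $\bU(F_v^+)$ is identified with $G:=\GL_n(K)$ for $K:=F_v^+$. Once a neat level $U^v$ away from $v$ and a weight at the other $p$-adic places are fixed, the $p$-adic automorphic forms on $\bU$ make up a Banach representation $\widehat S$ of $G$ with a commuting action of a Hecke algebra. An automorphic Galois representation $\rho:\mathrm{Gal}(\overline F/F)\to\GL_n(E)$, where $E/\Qp$ is large, gives a maximal ideal $\fm$ of this algebra and a locally analytic representation
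$$\Pi(\rho):=\widehat S[\fm]^{\mathrm{an}}.$$

A basic expectation of the $p$-adic Langlands program is that the restriction $\rho_v$ of $\rho$ to $\mathrm{Gal}(\overline K/K)$ can be read off from $\Pi(\rho)$. The locally algebraic vectors of $\Pi(\rho)$ are copies of a representation $\alg$, which records the Deligne--Fontaine module $D=D_{\mathrm{pst}}(\rho_v)$ and the Hodge--Tate weights. The missing information is the Hodge filtration, that is, a complete flag
$$D_{\tau,1}\subset D_{\tau,2}\subset\cdots\subset D_{\tau,n}=D_\tau$$
for each $\tau:K\hookrightarrow E$. We encode it by the lines $\ell_{\tau,j}(\rho_v):=\wedge^jD_{\tau,j}\subset\wedge^jD_\tau$.

For $K=\Qp$, Breuil \cite{Bre} conjectured where these lines are to be found. There should be admissible representations $\Pi^j$ of finite length, depending only on $\alg$, and isomorphisms $\Ext^1_G(\Pi^j,\alg)\cong\wedge^jD_\tau$, such that each embedding of $\alg$ into $\Pi(\rho)$ extends uniquely to the extension defined by $\ell_{\tau,j}(\rho_v)$.

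For $n=2$ we refer to \cite{Col,Eme,DL,QS}. For the Steinberg representation of $\GL_3(\Qp)$ the Hodge parameters are the higher $\mathscr L$-invariants, which are studied in \cite{Schr,Bre,BD1,Qia1}; the corresponding local theory for $\GL_n$ is developed in \cite{BQ,Qia2}. Crystalline representations are recovered from $\Pi(\rho)$ in \cite{Din,BD2} under Taylor--Wiles hypotheses, and there are partial extensions to semi-stable and potentially crystalline representations in \cite{He1,He2}. For $n\geq3$ all these works build the relevant representations from parabolic inductions, so they do not reach the case of irreducible $D$. In another direction, Scholze's functor \cite{SchLT} recovers a mod $p$ local Galois representation from a single Hecke eigenspace under hypotheses which include flatness over the Hecke algebra \cite{LQ}.

This article treats the case of irreducible $D$, in any dimension and over any $K$. From now on
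$$\alg=V_v^\vee\otimes\pi,$$
with $V_v$ an arbitrary irreducible $\Qp$-algebraic representation and $\pi$ an arbitrary absolutely irreducible supercuspidal representation of $G$. We take coefficients in the completion $L$ of the maximal unramified extension of $E$.

\begin{theo}[Theorem~\ref{theo: ext}, Lemma~\ref{lemm: frobenius}]\label{theo: intro local}
For each $\tau$ and each $1\leq j\leq n-1$ there are a locally analytic representation $\Pi^{\tau,j}$ of $G$ and an isomorphism
$$\Ext^1_G(\Pi^{\tau,j},\alg)\cong\wedge^jD_\tau\otimes_EL,$$
both depending only on $\alg$, for which Theorem~\ref{theo: intro global} holds. The dual of $\Pi^{\tau,j}$ is an isotypic part of a space of exact forms of top degree on the basic Rapoport--Zink tower over $\mathrm{Gr}(j,n)$.
\end{theo}

We write $\Sigma^{\tau,j}(\ell)$ for the extension attached to a line $\ell$. If $r$ is a de Rham representation with the Deligne--Fontaine module and the weights prescribed by $\alg$, we write $\Sigma(r)$ for the amalgamated sum over $\alg$ of all the $\Sigma^{\tau,j}(\ell_{\tau,j}(r))$.

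\begin{theo}[Theorem~\ref{theo: main}]\label{theo: intro global}
Assume that $\Pi(\rho)$ contains $\alg$.
\begin{enumerate}
\item There is a morphism $\Sigma^{\tau,j}(\ell)\to\Pi(\rho)$ which is non-zero on $\alg$ if and only if $\ell=\ell_{\tau,j}(\rho_v)$.
\item Some embedding $\alg\hookrightarrow\Pi(\rho)$ extends to $\Sigma(\rho_v)$. Every embedding extends if the automorphic representations of $\bU$ which give rise to $\rho$ have multiplicity one.
\end{enumerate}
\end{theo}

The multiplicity one property is part of the endoscopic classification \cite{KMSW}, and it is used nowhere else. The proof involves neither patching nor eigenvarieties.

\begin{coro}[Corollary~\ref{coro: determine}]\label{coro: intro}
If $\Pi(\rho)$ contains $\alg$, then the locally analytic $G$-representation $\Pi(\rho)$ determines $\rho_v$ up to isomorphism.
\end{coro}

\begin{rema}
These results fall short of Breuil's conjecture for supercuspidal $\pi$ in the following respects. We do not prove that $\Pi^{\tau,j}$ is admissible or of finite length. We also do not prove that the morphisms in Theorem~\ref{theo: intro global} are injective, or that they are determined by their restriction to $\alg$. The method needs $\pi$ to be supercuspidal and does not cover the Steinberg case of \cite{Qia1}.
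\end{rema}

\subsection{Exterior powers and the incidence variety}
There is a unitary Shimura variety $\Sh_j$ of signature $(j,n-j)$ whose basic locus is uniformized by the tower over $\mathrm{Gr}(j,n)$ and by $\bU$. Restricting a holomorphic form to this locus produces a morphism $\Sigma^{\tau,j}(\ell)\to\Pi(\rho)$ for some line $\ell$. This is the idea of Dospinescu and Le Bras \cite{DL} for $\GL_2(\Qp)$. For $j=1$ and $j=n-1$ the tower is Drinfeld's, but these two cases only see a line and a hyperplane of $D_\tau$.

For the other roots the difficulty is to identify $\ell$. The cohomology of $\Sh_j$ is related to the $j$-th exterior power of that of $\Sh_1$ by comparing traces of Frobenius. The cohomologies of the two local towers are related by geometric Satake. Nothing says in advance that these two identifications agree. As $\wedge^jD$ is usually reducible, they could differ by an automorphism which depends on $\rho$ and moves the Hodge line.

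We avoid the Galois representation in the cohomology of $\Sh_j$ altogether. The variety of pairs consisting of a line and a $j$-plane containing it gives a non-proper rigid analytic correspondence between $\Sh_1$ and $\Sh_j$. Its dimension is so small that a holomorphic form on $\Sh_j$ has zero cup product on it with a whole step of the Hodge filtration of $\Sh_1$ (Lemma~\ref{lemm: vanishing}). On the other hand this cup product is of local nature, and it computes the contraction $\wedge^jD_\tau\otimes D_\tau^\vee\to\wedge^{j-1}D_\tau$ (Proposition~\ref{prop: contraction}). Together the two facts force $\ell=\wedge^jD_{\tau,j}$.

In particular the $n-1$ lines which occur in completed cohomology are not independent, since they come from a single flag. This is the supercuspidal counterpart of the relation found in \cite{Qia1} among Breuil's four invariants for $\GL_3(\Qp)$, which was the starting point of this work.

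\subsection{Sketch of content}
Section~\ref{sec: prelim} fixes notation and states what we use from Scholze's motivic version \cite{SchB,SchM} of \cite{FS}. Section~\ref{sec: key} proves that the towers have no higher coherent cohomology. Section~\ref{sec: dR} computes their supercuspidal de Rham cohomology and the cup product on the incidence variety. Section~\ref{sec: ext} constructs $\Pi^{\tau,j}$ and computes the $\Ext$-group. Section~\ref{sec: global} proves Theorem~\ref{theo: intro global} and Corollary~\ref{coro: intro}.

\section{Preliminary}\label{sec: prelim}

\subsection{Some notation}
The field $E$ contains all conjugates of $K$ and is enlarged when necessary. Let $C$ be a completed algebraic closure of $L$ and $k$ its residue field. We fix $\tau$, view $K$ inside $E$ through $\tau$, and let $\breve K\subset L$ be its completed maximal unramified extension. Rigid spaces and stacks are over $\breve K$, and their coherent and de Rham cohomology is tensored with $L$. Extension of scalars from $E$ to $L$ is omitted from the notation.

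Locally analytic representations are taken on $L$-vector spaces of compact type, whose strong duals are nuclear Fr\'echet spaces \cite{ST}. The group $\Ext^1_G$ classifies strict extensions of such representations. For a smooth representation $\sigma$ we write $\sigma^\vee$ for the smooth dual and $\sigma^*$ for the full dual.

Write $V_v=\bigotimes_{\tau'}V_{\tau'}$, let $\lambda_1\geq\cdots\geq\lambda_n$ be the highest weight of $V_\tau$, and set
$$h_i:=\lambda_i+n-i,\qquad d_j:=j(n-j).$$
We normalize $\fm$ and the local Langlands correspondence so that $\rho$ is the representation found in the cohomology of the variety $\Sh_1$ of Section~\ref{sec: global}. The other usual conventions differ from this one by a Tate twist and possibly by duality, which exchanges $j$ and $n-j$. If $\Pi(\rho)$ contains $\alg$, then by \cite{Car} the module $D=D_{\mathrm{pst}}(\rho_v)$ is absolutely irreducible and depends only on $\alg$, and $D_{\tau,j}=\Fil^{h_j}D_\tau$. The automorphisms of $D$ are scalars, so the lines $\ell_{\tau,j}(\rho_v)$ are well defined.

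\subsection{The towers}\label{subsec: towers}
We follow \cite{FS,SW1,SW2}. Let $\Bun$ be the stack of rank $n$ bundles on the Fargues--Fontaine curve of $K$, base changed to $\mathrm{Spd}\,\breve K$, and let $\infty$ be the resulting divisor on the curve. Let $\cE_a$ be the semistable bundle of degree $a$ and $G_a:=\mathrm{Aut}(\cE_a)$, so that $G_0=G$. We have open immersions $i_a:BG_a\to\Bun$.

Let $\Hk_c$ be the stack of inclusions $\cE\subset\cE'$ whose cokernel is a vector bundle of rank $c$ on $\infty$. Both projections to $\Bun$ are Grassmannian bundles of relative dimension $d_c$. Let $\cM_{a,b}$ be the space of such inclusions $\cE_a\to\cE_b$, where $c=b-a$. It has an action of $G_a\times G_b$. Its quotient by a compact open subgroup of either factor is a smooth partially proper rigid space, namely a Rapoport--Zink space of EL type with level structure. We put
$$\cM_j:=\cM_{0,j},\qquad Y_j:=\cM_j/U_j$$
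for a small compact open subgroup $U_j\subset G_j$. Cohomology of $\cM_j$ always means the direct limit over $U_j$. Every $\cE\subset\cE_1$ of colength one is trivial, so $\cM_1/G\cong\mathbb P^{n-1}$.

The kernel $\Lambda_j$ of $\cE_0|_\infty\to\cE_j|_\infty$ defines a $G$-equivariant \'etale map $Y_j\to\mathrm{Gr}(j,n)$. It also defines a filtration of the trivial connection $V_v\otimes\cO$. Namely, choose a projector in $\mathfrak{gl}_n$ with image $\Lambda_j$ and let it act through $V_\tau$; then $\Fil^a$ is the sum of its eigenspaces with eigenvalue $\geq a$. We write $\Fil^{\max}$ for the last non-zero step, and
$$\omega_j:=\Omega^{d_j}\otimes\Fil^{\max}(V_v\otimes\cO).$$

The algebraic representation of $G_j$ with the same highest weights as $V_v$ defines a $p$-adic local system $\mathbb L_v$ on $Y_j$. After extending scalars along any $K\hookrightarrow E$, the bundle $\cE_j$ is the tensor product of the standard representation of $G_j$ with a line bundle coming from an isocrystal. As $\cE_0$ and $\cE_j$ agree away from $\infty$, we get an equivariant isomorphism
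\begin{equation}\label{eq: Be}
\mathbb L_v\otimes\mathbb B_e\cong V_v\otimes\mathbb B_e(\mathcal N).
\end{equation}
Here $\mathcal N$ is a rank one isocrystal with coefficients in $E$ and a Weil descent datum, depending only on $V_v$ and $j$, and $\mathbb B_e(\mathcal N)$ is the associated $\mathbb B_e$-module. Comparing the lattices at $\infty$ shows that the filtered connection attached to $\mathbb L_v$ is $V_v\otimes\cO$, up to the constant line coming from $\mathcal N$, which we trivialize.

\subsection{De Rham sheaves}
We need the formalism of \cite{FS} with de Rham cohomology in place of $\ell$-adic cohomology.

\begin{prop}\label{prop: formalism}
There is an $L$-linear six functor formalism $Z\mapsto\cD(Z)$ on small v-stacks over $\breve K$ with the following properties.
\begin{enumerate}
\item Smooth partially proper maps of rigid spaces are cohomologically smooth. For a smooth partially proper rigid space $Z$ we have $R\Gamma(Z,1)=R\Gamma_{\dR}(Z)$, functorially and compatibly with products.
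\item The category $\cD(BG_a)$ is the derived category of smooth representations of $G_a$. Geometric Satake gives operators $T_R$ on $\cD(\Bun)$, monoidal in $R\in\mathrm{Rep}(\GL_n)$. The operator $T_c$ attached to $\wedge^c\mathrm{Std}$ is pullback and pushforward along $\Hk_c$, from $\cE$ to $\cE'$, shifted by $[d_c]$. Its left and right adjoint $T_c^\vee$ is attached to the dual representation.
\item Perfect complexes on the stack of $n$-dimensional Weil--Deligne representations over $L$ act on $\cD(\Bun)$. The operator $T_R$ is the action of $R(\mathcal W)$, monoidally in $R$, where $\mathcal W$ is the tautological bundle. The semisimple parameters which this action assigns to representations on each stratum are those of \cite{FS}.
\end{enumerate}
\end{prop}
\begin{proof}
For Berkovich motives $\cD_{\mathrm{mot}}(-,L)$ the formalism is constructed in \cite{SchB}. The analogues of (2) and (3), linear over $\cD_{\mathrm{mot}}(k,L)$, are the content of \cite{SchM}; see Theorems~1.2 and 3.1 there, the spectral action being obtained as in \cite[Chapter X]{FS}. With rational coefficients, Berkovich motives over $C$ agree with rigid analytic motives, both being motives over $k$ with a monodromy operator \cite{SchB,BGV}. The same holds over $\breve K$ by Galois descent. The overconvergent de Rham realization of \cite{Vez} therefore gives a symmetric monoidal functor $\cD_{\mathrm{mot}}(\breve K,L)\to D(L)$ which commutes with colimits. On partially proper spaces it computes ordinary de Rham cohomology. As its source is generated by compact dualizable objects, it identifies $D(L)$ with the category of modules over a commutative algebra. We define $\cD(Z)$ as the category of modules in $\cD_{\mathrm{mot}}(Z,L)$ over the pullback of this algebra. The assertions then follow by extension of scalars.
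\end{proof}

Let $H$ be one of the groups $G_a$, acting on a smooth partially proper rigid space $Z$. We write $C_*(Z)\in\cD(BH)$ for the image of $1$ under the left adjoint of pullback along $[Z/H]\to BH$. Its homology groups $H_i(Z)$ are smooth representations, and
$$H^i_{\dR}(Z)=H_i(Z)^*,\qquad R\Gamma([Z/H],\cA)=R\Hom_H(C_*(Z),\cA)$$
for every smooth representation $\cA$. Let $P_U$ be the compact induction of the trivial representation of a compact open subgroup $U$. With $c=b-a$, base change gives (as in \cite[IX.3]{FS})
\begin{equation}\label{eq: hecke}
\begin{aligned}
i_a^*T_c^\vee i_{b!}P_U&=C_*(\cM_{a,b}/U)[-d_c]&&\text{for }U\subset G_b,\\
i_b^*T_ci_{a!}P_U&=C_*(\cM_{a,b}/U)[-d_c]&&\text{for }U\subset G_a.
\end{aligned}
\end{equation}

\section{A key result on coherent cohomology}\label{sec: key}

Hansen and Scholze conjectured that local Shimura varieties are Stein; see \cite{Han}, and \cite{Yan} for recent cases. We need only the following consequence of this property. We include a proof, without any claim of priority.

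\begin{prop}\label{prop: acyclic}
Let $U$ be a compact open subgroup of $G$ or of $G_j$, let $Y:=\cM_j/U$, and let $\cF$ be a coherent sheaf on $Y$. Then $H^q(Y,\cF)=0$ for $q>0$. In particular $H_i(Y)=0$ for $i>d_j$.
\end{prop}
\begin{proof}
We may shrink $U$. We shall exhaust $Y$ by quasi-compact open subsets which are acyclic for coherent sheaves.

\emph{Step 1: infinite level.} The slope of $\cE_j$ lies in $(0,1)$, so $\Hom(\cE_0,\cE_j)$ is the universal cover of a formal group. Over $C$ it is a perfectoid open polydisc, with coordinates $x_1,\dots,x_N$, and a small $U$ preserves the closed polydiscs $\{|x_m|\leq|p|^s\}$ for $s\in\mathbb Q_{>0}$. The maps of rank $\leq n-j$ at $\infty$ form a Zariski closed subset. Their determinants lie in $H^0(\cO(j)(-j\infty))\cong K$, and $\cM_j$ is the locus where the determinant is non-zero. Thus $\cM_{j,C}$ is a disjoint union, indexed by the valuation of the determinant, of open and closed parts of a Zariski closed subset. We work on one such piece.

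Its intersection $X_\infty=\mathrm{Spa}(R,R^+)$ with a closed polydisc is affinoid perfectoid \cite[II.2]{SchT}, and is the preimage of a quasi-compact open $X\subset Y$. After rescaling the coordinates, $X_\infty$ is given by $|x_m|\leq1$ and $R^+/R^{\circ\circ}$ is integral over $k[x_1,\dots,x_N]$. Let $X'\subset X$ be given by $|x_m|\leq|x_0|$, where $x_0$ is a non-zero algebraic constant with $|x_0|<1$. By Mittag-Leffler it is enough to show that $H^q(X,\cF)=0$ for $q>0$ and that $\cF(X)$ has dense image in $\cF(X')$. By taking traces, we may replace $X$ by a finite \'etale cover $X_\alpha$ obtained by deepening the level and enlarging the base field.

\emph{Step 2: a formal model.} By \cite[Theorem 6.5.4]{SW1}, $\cM_{j,C}$ is covered by affinoid perfectoids which are preimages of affinoids of finite level, and on which the functions of finite level are dense. We refine this covering of $X_\infty$ by a standard rational covering
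$$X_{\infty,i}=\{|f_l|\leq|f_i|\text{ for all }l\},$$
where $f_0,\dots,f_r\in R$ generate the unit ideal. After replacing the $f_l$ by the products $f_lx_m$ with $0\leq m\leq N$, we may assume that one of $x_0,\dots,x_N$ dominates the others on each $X_{\infty,i}$.

For $\alpha$ large, $X_{\infty,i}$ is the preimage of an affinoid $X_{\alpha,i}\subset X_\alpha$ on which the $f_l$ and the $x_m$ have close approximations. The intersection with $X_{\alpha,l}$ is cut out by $|f_l/f_i|=1$. Hence the formal schemes $\mathrm{Spf}\,\cO^\circ(X_{\alpha,i})$ glue to a formal model $\mathfrak X$ of $X_\alpha$. Let $\mathfrak X_0$ be its reduced special fibre. The approximations of the dominating $f_l$ generate an invertible subsheaf $\cL$ of $\cO_{\mathfrak X}[1/p]$, and those of the dominating $x_m$ generate another one $\cL'$. Both are trivial on the generic fibre. The restriction of $\cL'$ to $\mathfrak X_0$ is generated by the reductions of $x_0,\dots,x_N$.

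The reductions of the $x_m$ and the $f_l$ define a morphism $\mathfrak X_0\to\mathbb A^N_k\times\mathbb P^r_k$ which pulls $\cO(1)$ back to $\cL$. This morphism is finite. Indeed, the reduction of $\cO^\circ(X_{\alpha,i})$ is of finite type over $k$ and embeds into that of $\cO^+(X_{\infty,i})$, which is integral over $k[x_m,f_l/f_i]$.

\emph{Step 3: vanishing and approximation.} Let $\mathfrak F$ be a flat coherent model of $\cF$. The sheaf $\mathfrak F/p$ is a finite successive extension of coherent sheaves on $\mathfrak X_0$. The relative spectrum of $\bigoplus_{b\geq0}\cL'^b$ over $\mathfrak X_0$ is closed in $\mathfrak X_0\times\mathbb A^{N+1}$, so it is projective over an affine space with $\cL$ ample. Serre vanishing on it gives an integer $a$ such that
$$H^q(\mathfrak X,\mathfrak F/p\otimes\cL^a\otimes\cL'^b)=0\qquad\text{for all }q>0,\ b\geq0.$$
The \v{C}ech complexes are $p$-adically complete and torsion free. So the same vanishing holds for $\mathfrak F\otimes\cL^a\otimes\cL'^b$, and the sections of this sheaf modulo any power of $p$ lift. Inverting $p$ gives $H^q(X_\alpha,\cF)=0$.

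The preimage of $X'$ is the generic fibre of the open set $\mathfrak X'$ where the global section $x_0$ generates $\cL'$. Let $t$ be a section of $\mathfrak F\otimes\cL^a$ over $\mathfrak X'$ and let $e\geq1$. For $b$ large, $t\otimes x_0^b$ extends to $\mathfrak X$ modulo $p^e$. We lift this extension and divide it by the constant $x_0^b$. The result is an element of $\cF(X_\alpha)$ which is congruent to $t$ modulo $p^e$ on $\mathfrak X'$. This proves the density.
\end{proof}

\section{Computations of de Rham cohomology}\label{sec: dR}

Let $\mathfrak s_a$ be the Bernstein component of $G_a$ which contains the Jacquet--Langlands transfer of $\pi$. Let $\cD_a\subset\cD(\Bun)$ be the image of its derived category under $i_{a!}$. We omit $i_{a!}$ from the notation. The first part of the next proposition is the argument of \cite{AL} and \cite[X.2]{FS}. The use of the Stein property for the second part is suggested in \cite{Han}.

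\begin{prop}\label{prop: block}
There are an $n$-dimensional $L$-vector space $W$ and equivalences $A:\cD_a\to\cD_{a+1}$ such that, on $\bigoplus_a\cD_a$,
$$T_R=R(W)\otimes A^m$$
for every $R$ of central weight $m$, functorially and monoidally in $R$. The functor $A^j:\cD_0\to\cD_j$ is $t$-exact for $1\leq j\leq n-1$.
\end{prop}
\begin{proof}
The parameter of $\pi$ is irreducible \cite[Theorem IX.7.4]{FS}, so its unramified twists form a connected component of the stack of parameters. This component cuts out a direct summand of $\cD(\Bun)$. The objects of the summand vanish on the non-basic strata \cite[Theorem IX.7.2]{FS}, and on the basic strata it consists of the blocks $\mathfrak s_a$ by \cite{HKW}.

The component is a $\mathbb G_m$-gerbe over $\mathrm{Spec}\,L[t^{\pm1}]$, and is trivial once $E$ is large. Choose a line bundle $\chi$ of weight one on it. Then $\mathcal W\otimes\chi^{-1}$ descends to a projective, hence free, $L[t^{\pm1}]$-module. So $\mathcal W=W\otimes\chi$, and we let $A$ be the action of $\chi$. It raises the degree by one because $T_1$ does.

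Each $\cD_a$ is the derived category of a Laurent polynomial ring, which is a principal ideal domain. An equivalence between two such categories sends the free module of rank one to a shift of the free module of rank one. Hence $A^j[s]$ is $t$-exact for some integer $s$. By \eqref{eq: hecke} and Proposition~\ref{prop: acyclic}, both $A^j$ and $A^{-j}$ send projective objects into non-negative degrees. Therefore $s=0$.
\end{proof}

We set
$$\pi_j:=A^j\pi,\qquad W_j:=\wedge^jW,$$
so that $\pi_j$ is an irreducible supercuspidal representation of $G_j$ and $T_j\pi=W_j\otimes\pi_j$. For a smooth representation $H$ of $G_j$ we write $H[\pi_j]:=\Hom_{G_j}(\pi_j,H)$.

\begin{coro}\label{coro: dR}
For every smooth representation $\cA$ of $G$, the $\mathfrak s_j$-part of $H^*([\cM_j/G],\cA)$ is concentrated in degree $d_j$, and
$$H^{d_j}([\cM_j/G],\cA)[\pi_j]=W_j\otimes\Hom_G(\pi,\cA).$$
Likewise $H^{d_j}_{\dR}(\cM_j)[\pi_j]=W_j\otimes\pi^*$. The two identifications are compatible with the maps induced by linear forms on $\cA$.
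\end{coro}
\begin{proof}
By \eqref{eq: hecke}, the $\mathfrak s_j$-part of $C_*(Y_j)[-d_j]$ is the image under $W_j^\vee\otimes A^{-j}$ of the $\mathfrak s_j$-part of $P_{U_j}$. It is therefore a projective representation of $G$ placed in degree zero. Now present $\pi_j$ by sums of such $P_{U_j}$, and use $T_j^\vee\pi_j=W_j^\vee\otimes\pi$.
\end{proof}

For $w\in W_j$ and $x\in\pi_j^{U_j}$ we thus have a class $w\otimes x\in H^{d_j}([Y_j/G],\pi)$. It is the restriction of the corresponding section of $T_j\pi$ to the locus where the first bundle is trivial.

The stack $[Y_1/G]=[\mathbb P^{n-1}/U_1]$ is smooth over $BG$, and smooth and proper over $BU_1$. For admissible $\cA$, Poincar\'e duality therefore gives
\begin{equation}\label{eq: PD}
H^{n-1}([Y_1/G],\cA^\vee)=H^{n-1}([Y_1/G],\cA)^*.
\end{equation}
For $\cA=\pi$ the right hand side is the dual of $(T_1\pi)^{U_1}=W\otimes\pi_1^{U_1}$. So $b\in W^\vee$ and $u\in(\pi_1^\vee)^{U_1}$ define a class $b\otimes u\in H^{n-1}([Y_1/G],\pi^\vee)$.

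We now introduce the \emph{incidence variety}
$$I_j:=\{\Lambda_1\subset\Lambda_j\}\subset Y_1\times Y_j.$$
It is \'etale over a partial flag variety, hence smooth of dimension $d_j+j-1$. Pullback, cup product and the pairing $\pi\otimes\pi^\vee\to L$ define a product
$$H^{d_j}([Y_j/G],\pi)\times H^{n-1}([Y_1/G],\pi^\vee)\to H^{d_j+n-1}([I_j/G],L),\qquad(\alpha,\beta)\mapsto\alpha\cdot\beta.$$
We write $\iota_b:W_j\to W_{j-1}$ for the contraction with $b$.

\begin{prop}\label{prop: contraction}
If $x\neq0$, $u\neq0$ and $(w\otimes x)\cdot(b\otimes u)=0$, then $\iota_bw=0$.
\end{prop}
\begin{proof}
Let $\Delta:T_j\to T_{j-1}T_1$ be induced by the comultiplication of the exterior algebra. By Proposition~\ref{prop: block}, the composite
$$T_j\pi\xrightarrow{\ \Delta\ }T_{j-1}T_1\pi=T_{j-1}(W\otimes\pi_1)\xrightarrow{\ b\ }T_{j-1}\pi_1$$
is, up to sign, $\iota_b\otimes\mathrm{id}:W_j\otimes\pi_j\to W_{j-1}\otimes\pi_j$. Assume that $\iota_bw\neq0$. Then the image $\gamma\in(T_{j-1}\pi_1)^{U_j}$ of $w\otimes x$ is non-zero. By adjunction and \eqref{eq: hecke}, $\gamma$ is a non-zero $G_1$-equivariant map $H_{d_{j-1}}(\cM_{1,j}/U_j)\to\pi_1$. It is surjective since $\pi_1$ is irreducible. So $u\circ\gamma$ is a non-zero $U_1$-invariant de Rham class, that is,
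\begin{equation}\label{eq: nonzero}
0\neq u\circ\gamma\in H^{d_{j-1}}(B,L),\qquad B:=[\cM_{1,j}/(U_1\times U_j)].
\end{equation}

We compute this class geometrically. The operator $T_{j-1}T_1$ is given by the stack of chains $\cE\subset\cE'\subset\cE''$ with steps in $\Hk_1$ and $\Hk_{j-1}$. The chains with $(\cE\subset\cE'')\in\Hk_j$ form a smooth closed substack of codimension $j-1$, which is a $\mathbb P^{j-1}$-bundle over $\Hk_j$. Pullback to this substack followed by the Gysin map is a morphism in the Satake category from $\wedge^j\mathrm{Std}$ to $\wedge^{j-1}\mathrm{Std}\otimes\mathrm{Std}$. It is non-zero: the normal bundle restricts to the cotangent bundle on $\mathbb P^{j-1}$, so the composite with the transposed morphism is $\pm j$. The space of such morphisms is a line. Hence $\Delta$ is a non-zero multiple of this one.

Now restrict to the locus where $\cE'$ and $\cE''$ are semistable, with level structures $U_1$ and $U_j$. There $\cE$ is automatically trivial. The stack of chains becomes a $\mathbb P^{n-1}$-bundle $q:Z\to B$, and the closed substack becomes $e:[I_j/G]\hookrightarrow Z$. By the definition of \eqref{eq: PD}, the linear form $b\otimes u$ on $T_1\pi$ is cup product with the class $b\otimes u$ followed by integration along $\mathbb P^{n-1}$. So, up to a non-zero scalar,
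$$u\circ\gamma=q_*\big(e_*(w\otimes x)\cup(b\otimes u)\big)=(qe)_*\big((w\otimes x)\cdot(b\otimes u)\big),$$
by the projection formula. This vanishes by assumption, which contradicts \eqref{eq: nonzero}.
\end{proof}

\section{Computations of $\Ext$}\label{sec: ext}

We define
$$\Omega_j:=H^0(\cM_j,\omega_j)[\pi_j].$$
Evaluation at a non-zero vector of $\pi_j^{U_j}$ identifies $\Omega_j$ with a closed $G$-stable subspace of $H^0(Y_j,\omega_j)$, which is a nuclear Fr\'echet space because $Y_j$ is partially proper. The period map is \'etale and equivariant, so each affinoid of $Y_j$ is stable under an open subgroup of $G$ which acts analytically on it. As for Drinfeld's tower (see \cite{DL}), it follows that the strong dual
$$\widetilde\Pi^{\tau,j}:=\Omega_j'$$
is a locally analytic representation of $G$.

Let $G_j^0\subset G_j$ be the subgroup of elements whose reduced norm is a unit. It is the stabilizer of a piece $\cM_j^0\subset\cM_j$ on which the valuation of the determinant is constant, and $G_j$ permutes these pieces transitively. For an equivariant coherent sheaf $\cF$ we therefore have
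\begin{equation}\label{eq: exact}
H^0(\cM_j,\cF)[\pi_j]=\Hom_{G_j^0}\big(\pi_j,H^0(\cM_j^0,\cF)\big).
\end{equation}
Since $\pi_j$ is supercuspidal, its restriction to $G_j^0$ is finitely generated and projective. So \eqref{eq: exact} commutes with taking the cohomology of the de Rham complex. Moreover, as a module over the Lie algebra of $G$, the space $\Omega_j$ is a direct summand of a finite sum of copies of $H^0(\cM_j^0/U_j,\omega_j)$.

\begin{lemm}\label{lemm: class}
Taking de Rham classes defines a continuous surjection
$$\mathrm{cl}:\Omega_j\to V_v\otimes H^{d_j}_{\dR}(\cM_j)[\pi_j]=W_j\otimes(\alg)'.$$
\end{lemm}
\begin{proof}
The equality is Corollary~\ref{coro: dR}. Write $d=d_j$. The connection induces $\cO$-linear maps $\Omega^{d-1}\otimes\mathrm{gr}^{a+1}\to\Omega^d\otimes\mathrm{gr}^a$. Up to the twist by $\Omega^d$, they are given on each fibre by the action on $V_\tau$ of the nilpotent radical opposite to the stabilizer of $\Lambda_j$. As $V_\tau$ is generated by $\Fil^{\max}$ under this action, they are surjective whenever $\Fil^{a+1}\neq0$. By Proposition~\ref{prop: acyclic} and induction on $a$, every class in $V_v\otimes H^d_{\dR}(Y_j)$ is represented by a global section of $\omega_j$. Surjectivity now follows from \eqref{eq: exact}.

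For continuity we must show that each element of $H_d(Y_j)$ is a continuous linear form on $H^0(Y_j,\Omega^d)$. It vanishes on the forms which become exact on a sufficiently large member of the exhaustion constructed in the proof of Proposition~\ref{prop: acyclic}. These forms make up a subspace of finite codimension, by the finiteness of overconvergent de Rham cohomology \cite{GK}. This subspace is a continuous image of a Fr\'echet space, so it is closed by the open mapping theorem.
\end{proof}

We define $\Pi^{\tau,j}$ as the strong dual of the kernel of $\mathrm{cl}$. We obtain a strict exact sequence
\begin{equation}\label{eq: universal}
0\to W_j^\vee\otimes\alg\to\widetilde\Pi^{\tau,j}\to\Pi^{\tau,j}\to0.
\end{equation}
Let $\mathfrak g\cong\mathfrak{sl}_n(L)$ be the simple factor of $\mathrm{Lie}(G)\otimes_{\Qp}L$ indexed by $\tau$.

\begin{lemm}\label{lemm: lie}
We have $\Hom_{\mathfrak g}(V_\tau,\Omega_j)=\Ext^1_{\mathfrak g}(V_\tau,\Omega_j)=0$.
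\end{lemm}
\begin{proof}
Put $Y=\cM_j^0/U_j$ and $\cF=V_\tau^\vee\otimes\omega_j$. It suffices to prove that $H^i(\mathfrak g,H^0(Y,\cF))=0$ for $i\leq1$.

The action map $\mathfrak g\otimes\cO\to T_Y$ is surjective, and its kernel $\mathfrak p$ is the bundle of stabilizers of $\Lambda_j$. We filter the complex of sheaves $\Hom(\wedge^\bullet\mathfrak g,\cF)$ as in the Hochschild--Serre spectral sequence. The first page is $\Omega^a\otimes H^b(\mathfrak p,\cF)$, where $H^b(\mathfrak p,\cF)$ is the homogeneous bundle with fibres $H^b(\mathfrak p_y,\cF_y)$.

Let $z\in\mathfrak p_y$ be the traceless part of a projector onto $\Lambda_j$. It acts by $1$ on the nilpotent radical of $\mathfrak p_y$, which is the cotangent space at $y$. Its eigenvalues on $V_\tau^\vee\otimes\Fil^{\max}$ are $\geq0$. Hence its eigenvalues on $\Hom(\wedge^b\mathfrak p_y,\cF_y)$ are $\geq d_j-b$. Since $z$ acts trivially on $H^b(\mathfrak p_y,\cF_y)$, this group is zero for $b<d_j$.

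So the complex of sheaves has no cohomology in degrees $<d_j$, and therefore no hypercohomology in these degrees. We have $d_j\geq2$ because $n\geq3$. For $i\leq1$ the group $H^i(\mathfrak g,H^0(Y,\cF))$ injects into the $i$-th hypercohomology group, which proves the lemma.
\end{proof}

\begin{theo}\label{theo: ext}
The connecting map of \eqref{eq: universal} is an isomorphism $W_j\xrightarrow{\sim}\Ext^1_G(\Pi^{\tau,j},\alg)$.
\end{theo}
\begin{proof}
As $\Hom_G(W_j^\vee\otimes\alg,\alg)=W_j$, it is enough to show that $\Hom_G(\widetilde\Pi^{\tau,j},\alg)$ and $\Ext^1_G(\widetilde\Pi^{\tau,j},\alg)$ vanish. The $\mathfrak g$-module $(\alg)'$ is a direct sum of copies of $V_\tau$, so the first space is zero by Lemma~\ref{lemm: lie}.

An element of the second space gives a strict exact sequence of Fr\'echet spaces
$$0\to\Omega_j\to M\to(\alg)'\to0.$$
Let $M_0\subset M$ be the subspace killed by the annihilator of $V_\tau$ in $U(\mathfrak g)$. It is closed and $G$-stable. By Lemma~\ref{lemm: lie} it maps bijectively onto $(\alg)'$. By the open mapping theorem it splits the sequence.
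\end{proof}

The extension attached to a line $\ell\subset W_j$ is therefore
$$\Sigma^{\tau,j}(\ell)=\widetilde\Pi^{\tau,j}/(\ell^\perp\otimes\alg).$$

\section{Local-global compatibility}\label{sec: global}

We return to the global situation of the introduction. Let $V^v$ be the chosen algebraic representation of $\prod_{w\mid p,\,w\neq v}\bU(F_w^+)$ and put $V:=V_v\otimes V^v$. We consider functions $f$ on $\bU(\mathbb A^\infty)/U^v$ such that $f(\gamma g)=\gamma f(g)$ for $\gamma\in\bU(F^+)$. The continuous ones with values in $V^v$ form $\widehat S$. The locally constant ones with values in $V$ form a smooth admissible representation $\cA(V)$ of $G$, on which $G$ and the Hecke algebra act semisimply. We have
$$\Hom_G(\alg,\widehat S)=\Hom_G(\pi,\cA(V)).$$
Integration over $\bU(F^+)\backslash\bU(\mathbb A^\infty)$ gives the Petersson pairing, which identifies $\cA(V^\vee)$ with $\cA(V)^\vee$.

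For a rigid space $Z$ with an action of $G$ we put
$$Z^\natural:=\bU(F^+)\backslash\big(Z\times\bU(\mathbb A^{\infty,v})/U^v\big).$$
We use this for $Y_j$ and $I_j$, where the action is free and discontinuous. The representation $V$ defines a local system on $Z^\natural$. The map $Z^\natural\to[Z/G]$ has profinite fibres, so proper base change gives
\begin{equation}\label{eq: shapiro}
H^*_{\dR}(Z^\natural,V)=H^*([Z/G],\cA(V)),
\end{equation}
compatibly with products. We also have a Hecke equivariant isomorphism
\begin{equation}\label{eq: frobenius reciprocity}
H^0(\cM_j^\natural,\omega_j\otimes V^v)[\pi_j]\cong\Hom_G(\widetilde\Pi^{\tau,j},\widehat S^{\mathrm{an}}).
\end{equation}
Indeed, an element of the left hand side is an equivariant family $(\theta_g)_{g\in\bU(\mathbb A^{\infty,v})}$ of elements of $\Omega_j\otimes V^v$. It sends $\xi\in\widetilde\Pi^{\tau,j}$ to the function $(g_v,g)\mapsto\langle g_v\xi,\theta_g\rangle$. The inverse is evaluation at the points $(1,g)$, as $\Omega_j$ is reflexive. The restriction of this morphism to $W_j^\vee\otimes\alg$ is an element of $W_j\otimes\Hom_G(\pi,\cA(V))$. By construction it is the de Rham class of $\theta$, read through \eqref{eq: shapiro} and Corollary~\ref{coro: dR}.

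\subsection{The auxiliary Shimura varieties}
Fix an isomorphism $C\cong\mathbb C$. The embedding $F\to K\subset C$ then singles out a real place of $F^+$. Let $\bU_j$ be the inner form of $\bU$ which has signature $(j,n-j)$ at this place, is $G_j$ at $v$, and is unchanged elsewhere. It exists because the two local invariants cancel. It is anisotropic by our assumption on $F^+$. We choose the Shimura datum whose local tower at $v$ is $\cM_j$. This gives smooth projective varieties $\Sh_j$ over $F$, of level $U_jU^v$ and dimension $d_j$. They carry a $p$-adic local system $\mathbb L$ and a filtered connection $\cV$ attached to $V$. We pass to the limit over $U_j$ when we apply $[\pi_j]$.

The product of $\Sh_j$ with a finite Shimura variety for $\mathrm{Res}_{F_0/\mathbb Q}\mathbb G_m$ is of PEL type (compare \cite{RSZ}). After removing this factor, the following known results apply.
\begin{enumerate}
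\item[(a)] The basic locus of $\Sh_j$ over $\breve K$ is $Y_j^\natural$, compatibly with Hecke operators and Weil descent data, and $\Sh_1=Y_1^\natural$ \cite[Theorems 6.30 and 6.50]{RZ}. On this locus $\mathbb L=\mathbb L_v\otimes V^v$, and so $\cV=V\otimes\cO$ with the filtration of Section~\ref{subsec: towers}.
\item[(b)] There is a v-stack $\mathrm{Igs}\to\Bun$ such that $\Sh_j=\mathrm{Igs}\times_{\Bun}\Hk_j\times_{\Bun}BU_j$, equivariantly for $G_j$, and the basic locus is the preimage of $BG$ \cite{DHKZ}. The stack $\mathrm{Igs}$ is constructed by dividing out $p$-power quasi-isogenies modulo a pseudo-uniformizer. Hence the universal cover $\widetilde{\mathscr A}:=\varprojlim_p\mathscr A$ of the abelian scheme $\mathscr A\to\Sh_j$ descends to it.
\item[(c)] All irreducible constituents of the Galois representation $H^{n-1}_{\text{\'et}}(\Sh_{1,\overline F},\mathbb L)[\pi_1][\fm]$ are isomorphic to $\rho$. This is \cite[Theorem 1]{Kot2}, which applies because $\bU_1$ comes from a division algebra.
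\end{enumerate}

From now on $\Pi(\rho)$ contains $\alg$, and we put
$$Q:=\Hom_G(\pi,\cA(V)[\fm])=\Hom_G(\alg,\Pi(\rho))\neq0.$$

\begin{lemm}\label{lemm: clean}
Restriction to the basic locus is an isomorphism on the $\mathfrak s_j$-part of $H^*_{\dR}(\Sh_j,\cV)$. In particular $H^i_{\dR}(\Sh_j,\cV)[\pi_j][\fm]$ equals $W_j\otimes Q$ for $i=d_j$ and is zero otherwise.
\end{lemm}
\begin{proof}
For $m\geq0$, let $f$ be the map to $\Bun$ from the descent of $\widetilde{\mathscr A}^m$ to $\mathrm{Igs}$. By (b) and smooth base change,
$$R\Gamma(\widetilde{\mathscr A}^m,1)=R\Hom\big(T_j^\vee P_{U_j}[d_j],f_*1\big).$$
By Proposition~\ref{prop: block}, the $\mathfrak s_j$-part of $T_j^\vee P_{U_j}$ is extended by zero from $BG$. So the $\mathfrak s_j$-part of this cohomology is unchanged when we restrict to the basic locus. Multiplication by $p$ is an automorphism of the rational motive of an abelian scheme, so we may replace $\widetilde{\mathscr A}^m$ by $\mathscr A^m$.

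Up to a constant twist, $\cV$ is an equivariant direct summand of the relative de Rham cohomology of some $\mathscr A^m$. Multiplication by integers splits the Leray spectral sequence, over $\Sh_j$ and over its basic locus. This proves the first assertion. The second follows from (a), \eqref{eq: shapiro} and Corollary~\ref{coro: dR}.
\end{proof}

\begin{lemm}\label{lemm: holomorphic}
The classes of the forms in $H^0(\Sh_j,\Omega^{d_j}\otimes\Fil^{\max}\cV)[\pi_j][\fm]$ span a subspace of $W_j\otimes Q$ of dimension $\dim Q$.
\end{lemm}
\begin{proof}
We use Matsushima's formula. By Lemma~\ref{lemm: clean}, a $V$-cohomological automorphic representation of $\bU_j$ with component $\pi_j$ at $v$ has cohomology only in the middle degree. Its archimedean component is thus one of the $\binom nj$ discrete series $\delta$ in the packet of $V$. Each $\delta$ has one-dimensional cohomology, and exactly one of them accounts for the last step $H^0(\Omega^{d_j}\otimes\Fil^{\max}\cV)$ of the Hodge filtration \cite{Fal}. As $\dim W_j=\binom nj$, it remains to show that the multiplicity of $\delta\otimes\sigma^\infty$ is independent of $\delta$ whenever $\sigma_v=\pi_j$.

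This is Kottwitz's argument \cite[\S\S2--4]{Kot2}, with supercuspidality in place of his division algebra. Apply the trace formula for the compact quotient to $f_\delta f_vf^{\infty,v}$, where $f_\delta$ is a pseudo-coefficient of $\delta$ and $f_v$ lies in the ideal of the Hecke algebra belonging to $\mathfrak s_j$. The orbital integrals of $f_v$ vanish at non-elliptic semisimple elements. So $F[\gamma]$ is a field for every $\gamma$ which contributes. The centralizer of $\gamma$ is then the unitary group of a simple algebra, and its group $\mathfrak K$ of endoscopic characters is trivial. By \cite[\S9]{Kot1} the geometric side depends only on stable orbital integrals, and those of $f_\delta$ do not depend on $\delta$. On the spectral side, $f_\delta$ has non-zero trace only on cohomological unitary representations, which are discrete series here. Linear independence of characters finishes the proof.
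\end{proof}

We put $H:=H^{n-1}_{\text{\'et}}(\Sh_{1,C},\mathbb L)[\pi_1][\fm]$, a representation of $\mathrm{Gal}(\overline K/K)$. By Lemma~\ref{lemm: clean} and the comparison theorem \cite{SchH}, we have
\begin{equation}\label{eq: DdR}
D_{\dR}(H)_\tau\otimes_EL=H^{n-1}_{\dR}(\Sh_1,\cV)[\pi_1][\fm]=W\otimes Q.
\end{equation}
This puts a Hodge filtration on $W\otimes Q$.

\begin{lemm}\label{lemm: frobenius}
There is an isomorphism $W\cong D_\tau\otimes_EL$, which up to a scalar depends only on $\alg$, such that in every global situation \eqref{eq: DdR} is induced by an isomorphism $D_{\mathrm{pst}}(H)\cong D\otimes_EQ$. The latter does not depend on $\tau$.
\end{lemm}
\begin{proof}
The space $Y_1$ is an increasing union of smooth dagger affinoids $Z$. Each $Z$ has finite-dimensional Hyodo--Kato cohomology, and there is a functorial isomorphism
$$H^{n-1}_{\text{pro\'et}}(Z_C,\mathbb B_e)\cong\big(H^{n-1}_{\mathrm{HK}}(Z_C)\otimes B_{\mathrm{st}}\big)^{\varphi=1,N=0}$$
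compatible with the de Rham comparison \cite{CN,Bos}. The Weil descent datum makes $H^{n-1}_{\mathrm{HK}}(\cM_{1,C})$ a module over $\breve{\mathbb Q}_p$ with $\varphi$, $N$ and a semilinear action of the Weil group, all commuting with $G\times G_1$. By Corollary~\ref{coro: dR} and the Hyodo--Kato isomorphism, the $[\pi_1]$-part of $\mathcal N\otimes H^{n-1}_{\mathrm{HK}}(\cM_{1,C})$ has the form $\Hom_E(\pi,\mathbf D)$. Here $\mathbf D$ is a module of the same kind, of rank $n$ over $\breve{\mathbb Q}_p\otimes E$, whose de Rham realization at $\tau$ is $W$. It depends only on $\alg$.

Pull $H$ back along the uniformization maps $Y_1\times\{g\}\to\Sh_1$ and apply \eqref{eq: Be}. This gives morphisms
$$D_{\mathrm{pst}}(H)\to V\otimes\big(\mathcal N\otimes H^{n-1}_{\mathrm{HK}}(\cM_{1,C})\big)[\pi_1]$$
which commute with $\varphi$, $N$ and the Weil group, and which induce the pullback maps on de Rham cohomology. Taken together they form a morphism $D_{\mathrm{pst}}(H)\otimes\breve{\mathbb Q}_p\to\mathbf D\otimes_EQ$ which induces \eqref{eq: DdR} for every $\tau$. It is therefore an isomorphism.

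Extension of scalars to $\breve{\mathbb Q}_p$ is fully faithful on Deligne--Fontaine modules. So $\mathbf D$ comes from a direct summand of rank $n$ of $D_{\mathrm{pst}}(H)$, which is isomorphic to $D$ by (c). An isomorphism $\mathbf D\cong D\otimes\breve{\mathbb Q}_p$ is unique up to a scalar, and it gives the required identification.
\end{proof}

We use this identification from now on. Together with Theorem~\ref{theo: ext} it gives the isomorphism of Theorem~\ref{theo: intro local}. (If $\alg$ occurs in no global situation, any identification will do.)

By (c), and because $D$ is absolutely irreducible, a composition series of $H$ corresponds to a complete flag
$$0=Q_0\subset Q_1\subset\cdots\subset Q_r=Q.$$
The filtration induced on $W\otimes(Q_i/Q_{i-1})\cong D_\tau\otimes_EL$ is the Hodge filtration of $\rho_v$.

\subsection{The cup product on the incidence variety}

\begin{lemm}\label{lemm: vanishing}
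Let $\theta\in H^0(Y_j^\natural,\omega_j\otimes V^v)$ and $\eta\in\Fil^{j-\lambda_j}H^{n-1}_{\dR}(\Sh_1,\cV^\vee)$. Then the cup product of their pullbacks, contracted by $V\otimes V^\vee\to L$, is zero in $H^{d_j+n-1}_{\dR}(I_j^\natural)$.
\end{lemm}
\begin{proof}
The form $\theta$ is closed. Wedging with it and contracting therefore defines a morphism of complexes $\Omega^\bullet\otimes V^\vee\to\Omega^{\bullet+d_j}$ on $I_j^\natural$. The pullback of $\eta$ comes from the hypercohomology of the subcomplex with terms
$$\Omega^a\otimes\Fil_1^{j-\lambda_j-a}(V^\vee\otimes\cO),$$
where $\Fil_1$ is the filtration defined by $\Lambda_1$. We show that the morphism vanishes on this subcomplex.

For $a\geq j$ its target is zero, because $\dim I_j=d_j+j-1$. For $a\leq j-1$ it suffices to show that $\Fil_1^{1-\lambda_j}V_\tau^\vee$ is orthogonal to the subspace $\Fil^{\max}V_\tau$ defined by $\Lambda_j$. At a point of $I_j$, choose a basis with $\Lambda_1=\langle e_1\rangle$ and $\Lambda_j=\langle e_1,\dots,e_j\rangle$. Then $\Fil^{\max}V_\tau$ is the irreducible representation of $\GL_j\times\GL_{n-j}$ of highest weight $\lambda$, so its weights $\nu$ satisfy $\nu_1\geq\lambda_j$. But $\Fil_1^{1-\lambda_j}V_\tau^\vee$ pairs non-trivially only with the weights $\nu$ of $V_\tau$ such that $\nu_1\leq\lambda_j-1$.
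\end{proof}

Let $Z_j\subset W_j\otimes Q$ be the space of restrictions to $W_j^\vee\otimes\alg$ of the morphisms $\widetilde\Pi^{\tau,j}\to\Pi(\rho)$.

\begin{prop}\label{prop: graded}
For each $1\leq i\leq r$, the image of $Z_j\cap(W_j\otimes Q_i)$ in $W_j\otimes(Q_i/Q_{i-1})$ is the line $\ell_{\tau,j}(\rho_v)\otimes(Q_i/Q_{i-1})$.
\end{prop}
\begin{proof}
By \eqref{eq: frobenius reciprocity} and Lemma~\ref{lemm: holomorphic} we have $\dim Z_j\geq r$. It is therefore enough to prove that each of the $r$ images is contained in the stated line.

Choose a basis $f_1,\dots,f_r$ of $Q$ adapted to the flag, and let $\sum_{a\leq i}w_a\otimes f_a\in Z_j$. Fix non-zero vectors $x\in\pi_j^{U_j}$ and $u\in(\pi_1^\vee)^{U_1}$. By \eqref{eq: frobenius reciprocity} there is a form $\theta\in H^0(Y_j^\natural,\omega_j\otimes V^v)$ with class
$$\sum_{a\leq i}(w_a\otimes x)\otimes f_a\in H^{d_j}([Y_j/G],\pi)\otimes Q.$$

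Let $b\in W^\vee$ vanish on $D_{\tau,j}$. The linear form $b\otimes f_i^\vee$ on $W\otimes Q_i$ vanishes on $W\otimes Q_{i-1}$ and on $\Fil^{h_j}\cap(W\otimes Q_i)$. We extend it to a linear form $\sum_{a\geq i}b_a\otimes f_a^\vee$ on $W\otimes Q$ which vanishes on $\Fil^{h_j}$, so that $b_i=b$. The representation $\pi\otimes Q$ is an isotypic direct summand of $\cA(V)$, and $\pi^\vee\otimes Q^\vee$ is the dual summand of $\cA(V^\vee)$. We may thus define
$$\eta:=\sum_{a\geq i}(b_a\otimes u)\otimes f_a^\vee\in H^{n-1}([Y_1/G],\cA(V^\vee))=H^{n-1}_{\dR}(\Sh_1,\cV^\vee).$$

We claim that $\eta\in\Fil^{j-\lambda_j}$. For $\cA=\cA(V)$, the duality \eqref{eq: PD} is a perfect pairing between $H^{n-1}_{\dR}(\Sh_1,\cV)$ and $H^{n-1}_{\dR}(\Sh_1,\cV^\vee)$ which factors through the cup product to $H^{2n-2}_{\dR}(\Sh_1)$. Since $h_j+(j-\lambda_j)=n>\dim\Sh_1$, the subspaces $\Fil^{h_j}$ and $\Fil^{j-\lambda_j}$ are orthogonal. They have complementary dimensions by the usual Poincar\'e duality, so each is the annihilator of the other. As a linear form, $\eta$ factors through the projection to the $(\pi_1,\fm)$-isotypic part. This projection respects the Hodge filtration, so $\eta$ vanishes on $\Fil^{h_j}$ by construction. This proves the claim.

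By Lemma~\ref{lemm: vanishing}, the cup product of $\theta$ and $\eta$ is zero in
$$H^{d_j+n-1}_{\dR}(I_j^\natural)=H^{d_j+n-1}([I_j/G],\cA(L)),$$
where $\cA(L)$ is the space of automorphic forms of trivial weight. We apply the $G$-equivariant integration map $\cA(L)\to L$. It pairs $f_a$ with $f_a^\vee$, and $i$ is the only index which occurs in both sums. We obtain
$$(w_i\otimes x)\cdot(b\otimes u)=0.$$
By Proposition~\ref{prop: contraction}, $\iota_bw_i=0$. This holds for every $b$ which vanishes on $D_{\tau,j}$, and therefore $w_i\in\wedge^jD_{\tau,j}$.
\end{proof}

\subsection{The main result}

\begin{theo}\label{theo: main}
A line $\ell\subset W_j$ admits a morphism $\Sigma^{\tau,j}(\ell)\to\Pi(\rho)$ which is non-zero on $\alg$ if and only if $\ell=\ell_{\tau,j}(\rho_v)$. Every element of $Q_1$ extends to $\Sigma(\rho_v)$. If the automorphic representations of $\bU$ which give rise to $\rho$ have multiplicity one, then every element of $Q$ does.
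\end{theo}
\begin{proof}
Let $w$ span $\ell$ and let $f\in Q$ be non-zero. A morphism $\widetilde\Pi^{\tau,j}\to\Pi(\rho)$ with restriction $w\otimes f$ vanishes on $\ell^\perp\otimes\alg$. So $f$ extends to $\Sigma^{\tau,j}(\ell)$ if and only if $w\otimes f\in Z_j$.

If this holds, apply Proposition~\ref{prop: graded} to the least $i$ with $f\in Q_i$. It gives $\ell=\ell_{\tau,j}(\rho_v)$. Conversely, the case $i=1$ of the proposition says that $\ell_{\tau,j}(\rho_v)\otimes Q_1\subset Z_j$. The line $Q_1$ depends neither on $j$ nor on $\tau$, so its elements extend to the amalgamated sum $\Sigma(\rho_v)$.

Assume multiplicity one. Then $Q$ is a sum of pairwise non-isomorphic absolutely simple modules over the full Hecke algebra of level $U^v$. This algebra acts on $H$ and commutes with the Galois group. By \eqref{eq: DdR} each multiplicity space has dimension $n$, so it is isomorphic to $\rho_v$ by (c). Thus $H$ is a direct sum of copies of $\rho_v$, and any $E$-rational line of $Q$ can be taken as $Q_1$. These lines span $Q$.
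\end{proof}

\begin{coro}\label{coro: determine}
Let $\Pi(\rho)$ and $\Pi(\rho')$ come from two global situations, possibly different, with the same $K$ and $n$. Assume that $\Pi(\rho)$ contains $\alg$ and that there is an injective continuous $G$-equivariant map $\Pi(\rho)\to\Pi(\rho')$. Then $\rho_v\cong\rho'_v$.
\end{coro}
\begin{proof}
The representation $\Pi(\rho')$ also contains $\alg$, so $\rho_v$ and $\rho'_v$ have the same Deligne--Fontaine module and the same weights. By Theorem~\ref{theo: main} for $\rho$, there is a morphism $\Sigma(\rho_v)\to\Pi(\rho')$ which is non-zero on $\alg$. By Theorem~\ref{theo: main} for $\rho'$, we get $\ell_{\tau,j}(\rho_v)=\ell_{\tau,j}(\rho'_v)$ for all $\tau$ and $j$. Hence the two Hodge filtrations on $D$ coincide. Fontaine's functor is fully faithful, so $\rho_v\cong\rho'_v$.
\end{proof}

\end{document}
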